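\documentclass[12pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4,lmodern}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Coro}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\def\AA{{\mathbb A}}\def\PP{{\mathbb P}}\def\FF{{\mathbb F}}\def\ZZ{{\mathbb Z}}
\def\cO{{\mathcal O}}\def\cQ{{\mathcal Q}}\def\cT{{\mathcal T}}\def\cN{{\mathcal N}}
\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}\def\cC{{\mathcal C}}\def\cR{{\mathcal R}}\def\cF{{\mathcal F}}
\def\bM{{\mathbf M}}\def\bL{{\mathbf L}}
\def\mfa{{\mathfrak a}}\def\mfe{{\mathfrak e}}\def\mfm{{\mathfrak m}}
\def\mfX{{\mathfrak X}}\def\mfL{{\mathfrak L}}\def\mfS{{\mathfrak S}}\def\mfA{{\mathfrak A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\an}{\mathrm{an}}
\newcommand{\hH}{\widehat H}
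\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\God}{\operatorname{God}}

\begin{document}

\title{Signature for polynomial automorphisms over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q\geq 4$ be a power of $2$. We prove that, in every dimension $n$, each polynomial automorphism of $\AA^n$ over $\FF_q$ induces an even permutation of $\FF_q^n$. This answers a question of Maubach and determines, for all finite fields, which permutations come from automorphisms.

The signature is expressed as a secondary trace of Frobenius on pairs of points. Resolution of singularities is not used. It is replaced by a finiteness theorem for the cohomology of the limit of all compactifications of $\AA^n$.
\end{abstract}

\maketitle

\section{Introduction}

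Let $k=\FF_q$ and $X=\AA^n_k$. The group $\Aut(X)$ of polynomial automorphisms acts on the finite set $X(k)$, so it carries a signature $\eps:\Aut(X)\to\ZZ/2\ZZ$. Its \emph{tame} subgroup is generated by the affine and the triangular automorphisms. For $n\geq2$, Maubach \cite{Mau1} proved that the tame subgroup induces the whole symmetric group $\mfS(X(k))$ if $q$ is odd or $q=2$, and exactly the alternating group $\mfA(X(k))$ otherwise. He asked whether an odd automorphism exists over $\FF_4,\FF_8,\dots$; the note \cite{Mau2} is devoted to this problem. There is none for $n\leq 2$, where all automorphisms are tame \cite{vdK}. We settle the general case.

\begin{Thm}\label{main}
Let $q\geq4$ be a power of $2$ and let $n\geq1$. Every polynomial automorphism of $\AA^n$ over $\FF_q$ induces an even permutation of $\FF_q^n$.
\end{Thm}

With Maubach's theorem this gives:

\begin{Coro}
Let $n\geq 2$. The image of $\Aut(X)$ in $\mfS(X(k))$ is $\mfA(X(k))$ if $q\geq4$ is even, and $\mfS(X(k))$ otherwise. Hence, over any finite field, every automorphism agrees on $X(k)$ with a tame one.
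\end{Coro}

The closest earlier results concern surfaces. After work of Cantat \cite{Can}, birational permutations of $\PP^2$ over these fields were shown to be even by Asgarli, Lai, Nakahara and Zimmermann \cite{ALNZ}, and those of all rational surfaces by Genevois, Lonjou and Urech \cite{GLU}. Both proofs rely on generators of the plane Cremona group. Ours uses no generators. It does use the fact that Frobenius attracts towards infinity, and it does not cover birational maps.

Our model is Lacourte's signature for piecewise continuous bijections of the interval \cite{Lac}. It is a sum of two terms which depend on a partition, while the sum does not. Here we consider pairs of points of $X$, with the involution $\sigma$ which swaps them. As in Berlekamp's discriminant \cite{Berl}, functions $w$ with $w+\sigma w=1$ detect the order of a pair. We combine a sum over rational pairs with a trace of Frobenius on cohomology. The result is an element of $k$ attached to each total order on $X(k)$, which changes by $1$ under a transposition. The theorem follows once this element is shown to be independent of the coordinates.

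To compare the coordinates $x$ and $f(x)$ we need a common compactification, and it may be singular. We pass to the projective limit $\mfX$ of all normal projective compactifications of $X$. Let $D_1,D_2$ be the pull-backs of the two hyperplanes at infinity. For $\psi=c_1D_1+c_2D_2\neq0$ with real $c_i\geq0$, let $\mfa_\psi$ be the sheaf of functions on $\mfX$ which vanish at infinity to order greater than $\psi$.

\begin{Thm}\label{finite}
For every $\mu>1$, the map $H^*(\mfX,\mfa_{\mu\psi})\to H^*(\mfX,\mfa_\psi)$ has finite rank. It is zero if $c_1+c_2\deg f<1$.
\end{Thm}

Frobenius multiplies $\psi$ by $q$, so this is enough to take its trace. The proof builds on the vanishing theorem of Bartenwerfer \cite{Bar} and van der Put \cite{vdP} for polydiscs, together with an approximate splitting of Frobenius. The first assertion resembles Scholze's almost finiteness theorem \cite{Sch}, which concerns \'etale cohomology in characteristic zero.

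Sections \ref{prelim} and \ref{torsor} contain the linear algebra. Section \ref{infinity}, which only uses the notation for weights, proves Theorem \ref{finite}. Section \ref{pairs} deals with pairs of points, and Section \ref{proof} proves Theorem \ref{main}.

\section{Preliminaries}\label{prelim}

From now on $q\geq4$ is a power of $2$ and $f=(f_1,\dots,f_n)\in\Aut(X)$ is fixed; this is also the setting of Theorem \ref{finite}. There are no signs. For a graded map $u$ between cochain complexes we put $\partial u=du+ud$. Ranks and traces are summed over all degrees.

\subsection{Modules with an involution}

Let $\Lambda=k[\sigma]/(\sigma^2-1)$ and $\nu=1+\sigma$, so that $\nu^2=0$. Every $\Lambda$-module $M$ is a direct sum of copies of $k$ and $\Lambda$. We write $M^\sigma=\Ker\nu$ and $\hH(M)=M^\sigma/\nu M$. These functors are applied termwise to complexes.

\begin{Def}
An equivariant map $u$ is \emph{negligible} if $\hH(u)=0$. A \emph{primitive} of $u$ is a linear map $s$ such that $\nu s+s\nu=u$.
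\end{Def}

Negligible maps form an ideal. Two primitives of $u$ differ by an equivariant map.

\begin{Lem}\label{negl}
A negligible map has a primitive. A negligible endomorphism of finite rank has trace zero.
\end{Lem}

\begin{proof}
On a trivial summand $km$, choose $s(m)$ with $\nu s(m)=u(m)$. On a free summand $\Lambda m$, put $s(m)=0$ and $s(\nu m)=u(m)$. For the trace, restrict to a finite-dimensional submodule $M$ which contains the image and on which $u$ is still negligible. The contributions of $M/M^\sigma$ and $\nu M$ are equal, and that of $\hH(M)$ is zero.
\end{proof}

\subsection{Weights and cycles}

Let $X^{\an}$ be the Berkovich space of $X$ for the trivial absolute value of $k$. The divisors $D_1,D_2$ correspond to the functions
\[\psi_1=\log\max(1,|x_1|,\dots,|x_n|),\qquad \psi_2=\log\max(1,|f_1|,\dots,|f_n|).\]
They are positive on the same open set $X_\infty$, where their ratios are bounded. The \emph{weights} are the elements of the cone $\Omega$ of nonzero functions $c_1\psi_1+c_2\psi_2$ with $c_i\geq0$. They are compared pointwise on $X_\infty$. We denote by $\Omega_i$ the ray of $\psi_i$.

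\begin{Def}
A \emph{cycle} $\bM$, over $\Omega$ or over one of the rays, consists of complexes of $\Lambda$-modules $M_j(\psi)$ for $j=1,2,3$, of compatible transition maps $\iota:M_j(\alpha)\to M_j(\beta)$ for $\alpha\geq\beta$, and of termwise negligible chain maps
\[M_3(\psi)\xrightarrow{\ b\ }M_2(\psi)\xrightarrow{\ a\ }M_1(\psi)\xrightarrow{\ F\ }M_3(2\psi)\]
which commute with the transitions. It is \emph{compact} if $M_1(\mu\psi)\to M_1(\psi)$ is homotopic to a map of finite rank for all $\psi$ and all $\mu>1$. It is \emph{$\mu$-null at $\psi$} if $M_1(\mu\beta)\to M_1(\beta)$ is homotopic to zero whenever $\psi\leq\beta$ and $\mu\beta\leq2\psi$. Homotopies are equivariant.
\end{Def}

An extension of a $\mu$-null cycle by a $\mu'$-null one is $\mu\mu'$-null (see Lemma \ref{add}). In our applications $\mu$ can be made arbitrarily close to $1$ by the choice of $\psi$. We therefore say \emph{null at $\psi$} when $\mu$ is so close to $1$ that it stays below $1.1$ in the finitely many extensions that we form. An \emph{equivalence at $\psi$} is a morphism whose cone is null at $\psi$.

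\begin{Lem}\label{crit}
Assume that the cohomology of all $M_1(\psi)$ and $M_1(\psi)^\sigma$ lies in a fixed interval of $\ell$ degrees. Consider the maps induced on $H^*(M_1)$ and $H^*(\hH M_1)$ by the transition from $\mu\beta$ to $\beta$.
\begin{enumerate}
\item If they have finite rank for all $\beta$ and all $\mu>1$, then $\bM$ is compact.
\item If they vanish whenever $\psi\leq\beta$ and $\mu\beta\leq2\psi$, then $\bM$ is $\mu^C$-null at $\psi$, where $C$ depends only on $\ell$.
\end{enumerate}
\end{Lem}

\begin{proof}
Write $M=M_1$. Both hypotheses pass to the middle term of an exact sequence, at the cost of composing two transitions. By induction on the degree, the sequences
\[0\to M^\sigma\to M\to\nu M\to0,\qquad 0\to\nu M\to M^\sigma\to\hH M\to0\]
extend them to $H^*(M^\sigma)$.

The algebra $\cA=\operatorname{End}_\Lambda(k\oplus\Lambda)$ has global dimension $2$, and $M\mapsto M^\sigma\oplus M$ identifies $\Lambda$-modules with projective $\cA$-modules. So we can work in the derived category of $\cA$. By induction on truncation triangles, a composite of $\ell$ maps which vanish on cohomology is zero. The same induction modulo perfect complexes shows that a composite of $\ell$ maps of finite rank on cohomology factors through a perfect complex.
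\end{proof}

\section{Construction of the trace torsor}\label{torsor}

\subsection{Definitions}

Let $\bM$ be a compact cycle. We omit transition maps from formulas.

\begin{Def}
A \emph{regulator} is an equivariant map $H:M_1(\alpha)\to M_1(\beta)$ of degree $-1$, with $\alpha\geq\beta$, such that $P=\iota+\partial H$ has finite rank. A regulator $H^*$ \emph{precedes} $H$ if $\beta^*\geq\alpha$. A \emph{gauge at $\psi$} is a pair $g=(H,t)$, where $H$ is a regulator, $t$ is a termwise primitive of $b$ at some weight $\gamma$, and
\[\psi<\beta\leq\alpha<\tfrac32\psi<\gamma<2\psi.\]
\end{Def}

Choose a termwise primitive $s$ of $a$ at the weight $\frac32\psi$, and put $\omega=s\,\partial t$. The maps $\partial s$ and $\partial t$ are equivariant because $a$ and $b$ are chain maps. Let $(H',t')$ be a second gauge, and let $z:M_1(\frac32\psi)\to M_1(\psi)$ be equivariant of finite rank. Since $F$ is negligible, Lemma \ref{negl} shows that $\tr(\omega Fz)$ and $\tr(s(t+t')Fz)$ do not depend on $s$. With the Leibniz rule it also gives
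\begin{equation}\label{rules}
\tr(\omega F\,\partial z)=0,\qquad \tr\big((\omega+\omega')Fz\big)=\tr\big(s(t+t')F\,\partial z\big).
\end{equation}

Any finite set of regulators with weights below $\frac32\psi$ is preceded by another such regulator. Choose $H^*$ preceding $H$ and $H'$, and put
\[c_t(H,H^*)=\tr\big(\omega F(PH^*+HP^*)\big),\]
\[\delta(g,g')=c_t(H,H^*)+c_{t'}(H',H^*)+\tr\big(s(t+t')FP^*\big).\]

\begin{Lem}
The element $\delta(g,g')\in k$ does not depend on $H^*$, and $\delta(g,g')+\delta(g',g'')=\delta(g,g'')$.
\end{Lem}

\begin{proof}
It is enough to compare $H^*$ with some $H^{**}$ preceding it. The first rule of \eqref{rules}, applied to $z=PH^*H^{**}+HP^*H^{**}+HH^*P^{**}$, gives
\[c_t(H,H^{**})=c_t(H,H^*)+c_t(H^*,H^{**}).\]
The second one gives
\[c_t(H^*,H^{**})+c_{t'}(H^*,H^{**})=\tr\big(s(t+t')F(P^*+P^{**})\big).\]
Hence $\delta$ is unchanged. The cocycle relation is clear if one uses the same $H^*$ for the three gauges.
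\end{proof}

So the gauges at $\psi$ define elements of a $k$-torsor, with differences $\delta$. A gauge at $\psi$ is a gauge at all nearby weights, and $\delta$ is locally constant in $\psi$ by cyclicity of the trace. We get a local system of torsors on a convex set. We denote by $\cT(\bM)$ the torsor of its sections. It does not change when $\bM$ is restricted to a ray.

Suppose that $\bM$ is null at $\psi$. Then there are gauges with $P=0$ and $\alpha<1.2\,\psi$. They all define the same element, since we can take $P^*=0$. We call it the \emph{origin} of $\cT(\bM)$ at $\psi$. It is locally constant in $\psi$.

\subsection{Functoriality}

A subcycle is \emph{split} if it is a direct summand once the differentials are forgotten.

\begin{Lem}\label{add}
Let $\bM'\subset\bM$ be split, with quotient $\bM''$. If $\bM'$ and $\bM''$ are compact, or null at $\psi$, then so is $\bM$. In the compact case there is a canonical isomorphism from $\cT(\bM)$ to the sum of torsors $\cT(\bM')+\cT(\bM'')$. It respects origins and is associative for split filtrations.
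\end{Lem}

\begin{proof}
Take regulators $H'$ of $\bM'$ and $H''$ of $\bM''$, the second preceding the first, and extend them by zero to $\bM$. Put $H=H'+(\iota+\partial H')H''$. Then $H$ preserves $\bM'$, and $\iota+\partial H=(\iota+\partial H')(\iota+\partial H'')$ has finite rank. It is zero if the two given regulators have $P=0$. Choose $s$ and $t$ block diagonal. Gauges which preserve $\bM'$ induce gauges of $\bM'$ and $\bM''$, and $\delta$ is additive because traces are. The same construction applies to longer filtrations.
\end{proof}

\begin{Prop}\label{funct}
An equivalence at $\psi$ between compact cycles induces an isomorphism of their torsors. It is locally constant in $\psi$ and compatible with composition.
\end{Prop}

\begin{proof}
For a split inclusion, use Lemma \ref{add} and the origin of the quotient. This is transitive. In general, include both cycles in the mapping cylinder. For composable $u$ and $v$, the cylinders of $u$, $v$ and $vu$ are split subcycles of the homotopy colimit of the whole diagram, and they are equivalent to it. This gives $(vu)_*=v_*u_*$, and in particular $\mathrm{id}_*=\mathrm{id}$. The two definitions agree on a split inclusion, since its cylinder contains the cylinder of the identity of its source.
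\end{proof}

\section{Cohomology at infinity}\label{infinity}

We use the Berkovich topology \cite{Ber}. For a continuous real function $\varphi$, let $\cO_\varphi$ be the sheaf of analytic functions with $|g|<e^{-\varphi}$, and let $\cQ_\varphi=\cO/\cO_\varphi$. For $c>0$, let $\cO(c)$ be the sheaf of functions with $|g|<c$. On a compact subset we always use the restriction of the sheaf from the ambient space. Proper base change therefore applies.

\subsection{Lines}

\begin{Lem}\label{line}
Let $B$ be open in an analytic affine space, and let $\varphi$ be continuous on $\AA^1\times B$ and subharmonic on the geometric fibres. Assume that $\varphi\leq\kappa\log\max(1,|T|)+O(1)$ locally uniformly on $B$, with $\kappa<1$. Extend $\cO_\varphi$ to $\PP^1\times B$ by requiring vanishing at $T=\infty$. Then $Rp_*\cO_\varphi=0$, where $p$ is the projection to $B$.
\end{Lem}

\begin{proof}
The fibres have topological dimension $1$, and $Rp_*\cO(-\infty)=0$. So only $R^1$ is in question. After shrinking, a class is given by a \v Cech cocycle $g_{ij}$ with $|g_{ij}|e^\varphi\leq\theta<1$. Write $g_{ij}=g_i+g_j$, with $g_i$ vanishing at $\infty$. The functions $\log\max(\theta,|g_i|e^\varphi)$ glue. On each geometric fibre they give a subharmonic function equal to $\log\theta$ near $\infty$. It is constant by the maximum principle \cite[Chapter 8]{BR}. Thus $g_i\in\cO_\varphi$.
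\end{proof}

In dimension $1$, restriction to a closed subset is surjective on $H^1$. So $\cO_\varphi$ has no higher cohomology on any closed subset of a fibre. The next lemma is a form of the theorem of Bartenwerfer and van der Put.

\begin{Lem}\label{poly}
Let $U\subset B$ be compact, and let $V$ be a fibre product over $U$ of compact subsets $Z_1,\dots,Z_\ell$ of $U\times\AA^1$. Then $\cO(c)|_V$ has no higher direct image on $U$.
\end{Lem}

\begin{proof}
We forget the coordinates one at a time, starting from the last. Fix a point of $Z_1\times_U\dots\times_UZ_{m-1}$. Over it, replace $Z_m$ by $\PP^1$, and use functions which vanish at $\infty$. The resulting compact space is acyclic, by Lemma \ref{line} applied to the projection along $\PP^1$. By the Leray spectral sequence, the direct image of the sheaf on $\PP^1$ has no $H^1$. Hence it has no higher cohomology on the fibre of $Z_m$.
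\end{proof}

\subsection{An approximate splitting of Frobenius}

In this subsection $Q$ denotes a power of $q$. For a multi-index $m$, the notation $m<Q$ means that $0\leq m_j<Q$ for all $j$.

\begin{Lem}\label{split}
Let $U,W\subset X^{\an}$ be compact. Let $y_1,\dots,y_\ell$ be functions near $U$, and let $g_m$ be finitely many $n$-tuples of functions near $U$, such that $x=\sum_mg_m^Qy^m$. Let $\mathbb D$ be a closed polydisc of radii $r_j$, with $|y_j|\leq\lambda r_j$ on $U$, where $\lambda\geq1$. Assume that
\[h=\sum_mg_m^Q(y+T)^m\]
maps $U\times\mathbb D$ into $W$. If $\xi\in H^i(W,\cO(c))$ and $\xi^Q$ vanishes in $H^i(W,\cO(c'^Q))$, with $c'\geq c$, then $\xi$ vanishes in $H^i(U,\cO(\lambda^\ell c'))$.
\end{Lem}

\begin{proof}
Let $V=U\times\mathbb D$, and let $V'\to V$ be the cover given by $S_j^Q=y_j+T_j$. Denote the projections to $U$ by $p$ and $p'$. The map $V'\to W$ is $\sum g_mS^m$ followed by the $Q$-Frobenius morphism. The latter raises both functions and seminorms to the power $Q$. So $h^*\xi$ vanishes in $H^i(V',\cO(c'))$. By Lemma \ref{poly}, $h^*\xi$ is a class in $H^i(U,p_*\cO(c))$ which vanishes in $H^i(U,p'_*\cO(c'))$.

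Define $\Pi:p'_*\cO\to\cO$ as follows: reduce modulo $T$, expand in the basis $(S^m)_{m<Q}$, and take the coefficient of $1$. On $p_*\cO$ this is evaluation at $T=0$, which takes $h^*\xi$ to $\xi|_U$. A geometric fibre of $p'$ is the polydisc of centre $y^{1/Q}$ and radii $r_j^{1/Q}$. There we have
\[\Pi\Big(\sum_m u_m(S-y^{1/Q})^m\Big)=\sum_{m<Q}u_my^{m/Q}.\]
Hence $\Pi$ sends $p'_*\cO(c')$ into $\cO(\lambda^\ell c')$.
\end{proof}

A \emph{polyhedron} is an affinoid domain $\{|u_j|\leq r_j\}$ of $X^{\an}$, where the $u_j$ generate the ring of an affine open subset of $X$. Every point has a basis of polyhedral neighbourhoods. A polyhedron is stable under all sufficiently small translations, over any valued extension of $k$.

\begin{Lem}\label{bounded}
For each polyhedron $W$ there is $C$ such that the maps $H^i(W,\cO(c))\to H^i(W,\cO(Cc))$ vanish for all $i>0$ and $c>0$.
\end{Lem}

\begin{proof}
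Represent $\xi$ on a finite affinoid cover of a slightly larger polyhedron, such that the interiors cover $W$. The augmented \v Cech complex of $\cO$ is exact and admissible, and its norms are equivalent to the spectral norms \cite[2.2.5 and 2.1.4]{Ber}. So $\xi^Q$ is the coboundary of a cochain of norm at most $C'c^Q$, with $C'$ independent of $Q$. For large $Q$ this is less than $(2c)^Q$. Apply Lemma \ref{split} with $U=W$, $y=x$, $h=x+T$ and a small polydisc.
\end{proof}

\begin{Prop}\label{local}
Let $\lambda>1$. Every neighbourhood $W$ of a point $v\in X^{\an}$ contains a compact neighbourhood $U$ such that the maps $H^i(W,\cO(c))\to H^i(U,\cO(\lambda c))$ vanish for all $i>0$ and $c>0$.
\end{Prop}

\begin{proof}
We may assume that $W$ is a polyhedron. Fix $\theta>1$. The completed residue field $K$ of $v$ has degree $2^d$ over $K^2$, with $d\leq n$. Choose a tower of quadratic extensions from $K^2$ to $K$. Its terms are closed. At each step choose a generator whose absolute value is close to its distance from the previous field. We get a $2$-basis $y_1,\dots,y_d$ such that each term of the expansion $g=\sum_{m<2}g_m^2y^m$ has absolute value at most $\theta|g|$. After a small perturbation, the $y_j$ come from rational functions defined at $v$. By iteration,
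\[g=\sum_{m<Q}g_m^Qy^m\qquad\text{with}\qquad|g_m^Qy^m|\leq\theta^Q|g|.\]

Let $\Theta:K\to K[[T]]$ be the Taylor homomorphism, defined by
\[\Theta(g)\equiv\sum_{m<Q} g_m^Q(y+T)^m\pmod{T_1^Q,\dots,T_d^Q}.\]
The last two displays hold for every power of $2$ in place of $Q$. So the coefficient of $T^m$ in $\Theta(g)$ has absolute value at most $\theta^{2|m|}|g|/|y^m|$. On the polydisc of radii $r_j=\theta^{-4}|y_j|$ we obtain
\[|\Theta(g)-g|\leq\theta^{-2}|g|.\]
It follows that $\Theta(x)$ maps this whole polydisc to the point $v$. Expand the coordinates as $x=\sum g_m^Qy^m$. Then $\Theta(x)=\sum\Theta(g_m)^Q(y+T)^m$ differs from $\sum g_m^Q(y+T)^m$ by at most $\theta^{-Q}|x|$.

Choose $r'>0$ such that all translates of $v$ by vectors of size at most $r'$ lie in the interior of $W$. Choose $Q$ with $\theta^{-Q}|x|<r'$ and $C\leq\theta^Q$, where $C$ is given by Lemma \ref{bounded}. Replace the $g_m$ by very close rational functions, and put $y'=x-\sum g_m^Qy^m$, so that $|y'|<r'$ at $v$. Consider
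\[h=\sum_m g_m^Q(y+T)^m+(y'+T'),\qquad|T_j|\leq r_j,\quad|T'|\leq r'.\]
It maps the fibre over $v$ into the interior of $W$. By properness the same holds over a compact neighbourhood $U$, on which we may assume that $|y_j|\leq\theta^5r_j$ and $|y'|\leq r'$. By Lemma \ref{bounded}, the hypothesis of Lemma \ref{split} holds for every class, with $c'=\theta c$. The total loss is at most $\theta^{10n+1}$, which is less than $\lambda$ for suitable $\theta$.
\end{proof}

\subsection{Proof of Theorem \ref{finite}}

We recall the structure of $\mfX$; see \cite{Tem} and \cite{FK}. Let $j:X\to\mfX$ be the inclusion. A point of $\mfX\smallsetminus X$ is given by a point $\mathfrak p\in X$ and a valuation ring $V$ of its residue field. Its local ring $O$ is the preimage of $V$ in $\cO_{X,\mathfrak p}$, and $\cO_{X,\mathfrak p}=O[1/u]$ for a local equation $u$ of $D_1$. Taking the associated real valuation defines a quotient map
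\[\rho:\mfX\smallsetminus X\longrightarrow\mfL=\{\psi_1=1\}\subset X^{\an}.\]
The space $\mfL$ is compact. Each fibre of $\rho$ has a generic point and is an intersection of quasi-compact open sets. Hence $\rho^{-1}$ preserves cohomology, and the same holds over an open subset of a compactification, with its compact image in $\mfL$.

The ideal $\mfa_\psi$ is defined by $|g|<e^{-\psi}$ at the image under $\rho$. This also makes sense for $\psi=0$. Rational functions are dense in completed residue fields, so there is an exact sequence
\begin{equation}\label{link}
0\to\mfa_\psi\to j_*\cO_X\to\rho^{-1}\cQ_\psi\to0.
\end{equation}
Raising seminorms to positive powers identifies $X_\infty$ with $\mfL\times\mathbb R_{>0}$, and $\cQ_\psi$ is constant along the rays.

Let $\Gamma_1$ and $\Gamma_2$ be the copies of $\PP^n$ which compactify $X$ through $x$ and $f$. Let $\Gamma$ be the normalization of the closure of $X$ in $\Gamma_1\times\Gamma_2$. On a normal compactification $Z$ on which the divisor $\psi$ is defined, put $\mfa_{Z,\psi}=\cO_Z(-A(\psi))$. Here $A(\psi)$ is the least integral divisor at infinity whose coefficients strictly exceed those of $\psi$. This sheaf is the direct image of $\mfa_\psi$, and $\mfa_\psi$ is the colimit of the $\mfa_{Z,\psi}$.

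\begin{Lem}\label{shift}
There is $M$ such that the transition from $\psi+M\psi_1$ to $\psi$ kills the kernel and the cokernel of $H^*(\Gamma,\mfa_{\Gamma,\bullet})\to H^*(\mfX,\mfa_\bullet)$, for every weight $\psi$.
\end{Lem}

\begin{proof}
Let $\pi:\mfX\to\Gamma$ be the projection. Cover the boundary of $\Gamma$ by affine open sets $U$ on which some $1/x_j$ is an equation of $D_1$. The points of $\mfL$ centred in $U$ form a polyhedron $W$, and $\cO(U\cap X)$ is dense in $\cO(W)$. By \eqref{link} and Tate's acyclicity theorem, $H^i(\pi^{-1}U,\mfa_0)=H^i(W,\cO(1))$ for $i>0$. By Lemma \ref{bounded}, the sheaves $R^i\pi_*\mfa_0$ with $i>0$ are killed by a power of $\cO(-D_1)$. They vanish for $i>n$.

If $c_1,c_2$ are integers, $\mfa_\psi$ is a twist of $\mfa_0$ by a line bundle on $\Gamma$, and the Leray spectral sequence gives the result. Every weight is within bounded distance of such a weight.
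\end{proof}

\begin{proof}[Proof of finiteness]
By Lemma \ref{shift}, $H^*(\mfa_{\psi+M\psi_1})\to H^*(\mfa_\psi)$ has finite rank. Put
\[\cF_\eta=\cO_{\psi+\eta\psi_1}/\cO_{\psi+(\eta+M)\psi_1}.\]
It is then enough to show that $H^i(\mfL,\cF_\eta)\to H^i(\mfL,\cF_0)$ has finite rank for $\eta>0$. These sheaves are constant along rays. So it suffices to prove the following: for compact subsets of $X_\infty$ with $K\subset\operatorname{int}K'$, and for $\eta'>\eta$, the map $H^i(K',\cF_{\eta'})\to H^i(K,\cF_\eta)$ has finite rank.

We first check this when $K$ is a small neighbourhood of a point. There the weights are nearly constant, so the map of sheaves factors through $\cO(c)/\cO(c')\to\cO(\lambda^2c)/\cO(\lambda^2c')$ for some $\lambda>1$. Two applications of Proposition \ref{local} kill $H^i$ for $i>0$. For $i=0$, one application shows that the sections come from uniformly bounded functions on a fixed polyhedron. These are uniformly bounded power series in its defining functions. After all the radii are decreased, only finitely many monomials matter modulo $\cO(c')$.

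We conclude by induction on $i$, following Wilder's argument \cite[\S II.17]{Bre}. Fix $K',\eta',\eta$. Call $K$ good if $H^i(K',\cF_{\eta'})\to H^i(K'',\cF_{\eta''})$ has finite rank for some compact neighbourhood $K''$ of $K$ and some $\eta''>\eta$. Each interior point of $K'$ has a good neighbourhood. Suppose that $K_1,K_2$ are good. By Mayer--Vietoris, on a subspace of finite codimension the restrictions to $K_1''\cup K_2''$ come from $H^{i-1}(K''_1\cap K''_2,\cF_{\eta''})$. By induction, this group has finite-dimensional image once we shrink the neighbourhoods and decrease $\eta''$ slightly. So $K_1\cup K_2$ is good.
\end{proof}

\begin{proof}[Proof of vanishing]
Let $c_1+c_2\deg f<1$ and let $L$ be large. We show that $H^*(\mfa_\psi)\to H^*(\mfa_{\psi-\psi_1/L})$ is zero. This is enough, because the condition on $\psi$ is open.

Let $Z$ be the polydisc of radius $e^L$, and let $Z'$ be obtained by increasing its first radius to $r$. Let $p$ forget $x_1$. Lemma \ref{line} applies to $\psi-1$, so $\cO_{\psi-1}|_{Z'}$ has no higher direct image under $p$. A section of its direct image is bounded, on each fibre, by its value at the Gauss point of radius $r$. This bound $c$ tends to $0$ uniformly as $r\to\infty$. For large $r$, the restriction
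\[H^{i+1}(Z',\cO_{\psi-1})\to H^{i+1}(Z,\cO_{\psi-1})\qquad(i\geq0)\]
thus factors through $H^{i+1}(Z,\cO(c))$, which is zero by Lemma \ref{poly}. Hence every class in $H^i(X^{\an},\cQ_{\psi-1})$ restricts on $Z$ to a class coming from $H^i(Z,\cO)$. This group is $k[x]$ for $i=0$, and zero otherwise.

Now represent a class in $H^i(\mfL,\cQ_\psi)$ by bounded rational functions on a finite cover, and extend the cocycle along rays. Its image in $\cQ_{\psi-1}$ vanishes where $\psi_1$ is small. So it extends by zero to $X^{\an}$. On the slice $\{\psi_1=L\}\subset Z$, the sheaf $\cQ_{\psi-1}$ is $\cQ_{\psi-\psi_1/L}$. There the class is zero if $i>0$, and comes from a polynomial if $i=0$. We conclude by \eqref{link}, since $H^0(\mfa_\psi)=0$.
\end{proof}

\section{Cycles attached to pairs of points}\label{pairs}

The involution $\sigma$ swaps the factors of $Z\times Z$. Equivariant sheaves are regarded as sheaves on the quotient by $\sigma$. Away from the diagonal their $\hH$ vanishes. A cycle of sheaves gives a cycle by taking global sections of the cosimplicial Godement resolution, denoted by $\God$. This functor is exact, so it commutes with $\hH$ and preserves negligible maps. It is also functorial in the space. The map $F$ will always be induced by the $q$-th power.

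\subsection{The limit cycle}

The first step of the next proof is the case $p=2$ of an argument of Gabber \cite[Appendix A]{KST}.

\begin{Lem}\label{diag}
Let $O$ be a local ring of $\mfX$ and $I=\Ker(O\otimes_kO\to O)$. Then $I^j/I^{j+1}$ is torsion-free, and $I^{j+1}\to I^j$ is negligible for all $j\geq1$.
\end{Lem}

\begin{proof}
We claim that each finite subset of $O$ lies in a subring $O^2[y]$, where $y\in O^n$ is a $2$-basis of $k(X)$. This is clear at points of $X$. At other points use the notation $\mathfrak p,V,u$ above. A tower of quadratic extensions gives valuation rings $V^2=V_0\subset\dots\subset V_d=V$. The $V_{i-1}$-module $V_i/V_{i-1}$ is torsion-free of rank one. So a finite subset of $V_i$ lies in some $V_{i-1}+V_{i-1}y_i$, and descending induction proves the analogous claim for $V$. Lift the $y_i$ to $O$. Complete them by regular parameters of $\cO_{X,\mathfrak p}$ divided by a large even power of $u$. This proves the claim.

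It follows that $\Omega^1_O$ is flat. The surjection $\Sym^j\Omega^1_O\to I^j/I^{j+1}$ is generically bijective, hence bijective. On $\Sym\Omega^1_O$ the operator $\nu$ induces the derivation $g\mapsto dg$, $dg\mapsto0$. For $O^2[y]$ this is a tensor product over $O^2$ of complexes with basis $dy_i^m,\ y_i\,dy_i^m$. So its cohomology is $O^2$, in degree $0$, and the same is true in the limit.

An invariant tensor has the form $\nu r+g\otimes g$. If it belongs to $I$, then $g=0$. Suppose that $\nu r\in I^{j+1}$ and $r\in I^i$, with $i<j$. The class of $r$ in $I^i/I^{i+1}$ is closed. We can thus move $r$ into $I^{i+1}$ without changing $\nu r$, by adding some $g\otimes g$ if $i=0$, and some $\nu r'$ otherwise.
\end{proof}

On the limit of the spaces $(Z\times Z)/\sigma$, let $I$ be the ideal of the diagonal and let $\cN=\mfa_\psi\boxtimes\mfa_\psi$. The map $\cN\to\mfa_{2\psi}$ need not be surjective, so we replace its kernel by a two-term complex. Put
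\[E_1=\mfa_{2\psi}\ \text{ (on the diagonal)},\qquad E_j=\cN/(\cN\cap I^j)\quad(j=2,3).\]
Let $\sigma$ act on $\Lambda\otimes E_j$ through $\Lambda$, so that the action map to $E_j$ is equivariant. Define complexes in degrees $0$ and $1$ by
\[U_j=\cN\times_{E_j}(\Lambda\otimes E_j),\qquad\cR_j(\psi)=[\,U_j\to\Lambda\otimes E_j\,].\]
The maps $a$ and $b$ are the evident ones. On $E_1$ we define $F(z)=z^q\otimes1\bmod I^3$. With $u=z^{q/4}\otimes1$ and $u'=\sigma u$ we have
\begin{equation}\label{four}
u^4=uu'(u^2+uu'+u'^2)+u(u+u')^3.
\end{equation}
So $F(z)$ lies in $E_3(2\psi)$ and has an invariant lift to $\cN(2\psi)$. This is compatible with the $q$-th power on $\cN$.

\begin{Prop}\label{limit}
The cycle $\God\cR$ is well defined and compact. It is null at all sufficiently small weights.
\end{Prop}

\begin{proof}
For $j=2,3$ we have $\hH(U_j)=\hH(\cN\cap I^j)$. A stalk of $\mfa_\psi$ is a directed union of principal ideals $(g)$. By torsion-freeness, $\cN\cap I^j$ is the union of the $(g\otimes g)I^j$. So $a$ and $b$ are negligible by Lemma \ref{diag}. The exact sequence
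\[0\to U_1\to\cN\oplus(\Lambda\otimes E_1)\to E_1\to0\]
gives $\hH(U_1)=\mfa_{2\psi}/\{g^2:g\in\mfa_\psi\}$, where $z$ is represented by $(0,\nu\otimes z)$. The image of this element under $F$ is $\nu(r,1\otimes F(z))$, where $r$ is the invariant lift given by \eqref{four}. So $F$ is negligible.

Put $C(\psi)=R\Gamma(\mfX,\mfa_\psi)$. By the K\"unneth formula, $\God\cR_1$ and $\hH\God\cR_1$ compute, up to a shift, the cones of
\begin{equation}\label{cones}
C(\psi)\otimes C(\psi)\to C(2\psi)\qquad\text{and}\qquad C(\psi)\xrightarrow{\,g\mapsto g^2\,}C(2\psi).
\end{equation}
We conclude by Theorem \ref{finite} and Lemma \ref{crit}.
\end{proof}

We write $\cT=\cT(\God\cR)$. We denote by $\mathbf 0\in\cT$ the common origin at the small weights, which form a convex set.

\subsection{Coherent cycles}

Let $Z$ be $\Gamma$, $\Gamma_1$ or $\Gamma_2$. For $\Gamma_i$ we only use weights in $\Omega_i$. Let $I_Z$ be the ideal of the diagonal of $Z\times Z$. Put $\mfe_Z=\cO(-D)\boxtimes\cO(-D)$, where $D=D_1$ for $\Gamma$ and $D=D_i$ for $\Gamma_i$. Define
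\[J_Z=I_Z\,\mfe_Z^{m_Z},\qquad\cC_{Z,j}(\psi)=J_Z^j\cdot(\mfa_{Z,\psi}\boxtimes\mfa_{Z,\psi}).\]
By Lemma \ref{diag}, the maps $\hH(\cC_{Z,j+1})\to\hH(\cC_{Z,j})$ vanish over $X\times X$. Up to twists by $D_1$ and $D_2$ there are only finitely many sheaves $\mfa_{Z,\psi}$. So for large $m_Z$ these maps vanish everywhere for $j=1,2,3$. Since $q\geq4$, the map $F$ factors through $\cC_{Z,4}$. Hence $\cC_Z$ is a cycle.

We take $m_\Gamma$ so large that $J_\Gamma\subset I_{\Gamma_i}\cO$ for $i=1,2$. Then we take $m_{\Gamma_1}=m_{\Gamma_2}$ so large that $J_{\Gamma_i}\cO\subset J_\Gamma$. There are now morphisms $\cC_{\Gamma_i}\to\cC_\Gamma\to\cR$.

Let $B$ be the blow-up of the diagonal of $X\times X$, and let $B_{\Gamma_i}$ be the blow-up of $I_{\Gamma_i}$. Let $B_\Gamma$ be the closure of $B$ in the product of the blow-ups of $I_\Gamma$, $I_{\Gamma_1}$ and $I_{\Gamma_2}$. Put $Y_Z=B_Z/\sigma$. Locally on $Y_Z$, the ideal $I_Z\cO_{B_Z}$ is generated by some invariant element $g\otimes1+1\otimes g$. The function
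\begin{equation}\label{w}
w=\frac{g\otimes1}{g\otimes1+1\otimes g}
\end{equation}
satisfies $w+\sigma w=1$ and $wI_Z\subset\cO_{B_Z}$. The ideals $\cB_{Z,j}(\psi)=\cC_{Z,j}(\psi)\cO_{B_Z}$ therefore form a cycle, in which $w\sigma$ is a local primitive of $a$ and of $b$.

\begin{Lem}\label{large}
After applying $\God$, these cycles are compact. The morphisms
\[\cC_{\Gamma_i}\to\cC_\Gamma,\qquad\cB_{\Gamma_i}\to\cB_\Gamma,\qquad\cC_Z\to\cB_Z,\qquad\cC_\Gamma\to\cR\]
are equivalences at all sufficiently large weights at which they are defined.
\end{Lem}

\begin{proof}
Compactness follows from Lemma \ref{crit}, since the cohomology is finite-dimensional. We claim that the first three morphisms induce, over $X\times X$, isomorphisms on the derived direct images of the first component and of its $\hH$. This is trivial for the first two.

For the third, let $I$ be the ideal of the diagonal, either on $X\times X$ or on $B$. In both cases $\sigma$ acts trivially on $I^j/I^{j+1}$, and $I^{j+1}\to I^j$ is negligible for $j\geq1$. It follows that $\nu$ induces a resolution
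\[0\to\hH(I)\to I/I^2\to I^2/I^3\to\cdots.\]
The powers of $I$ on $B$ have no higher direct images, and their direct images are the powers of $I$. This proves the claim.

The cones thus have coherent cohomology sheaves supported at infinity. For integral weights they are twists of a fixed complex. As in Lemma \ref{shift}, a fixed shift of the weight kills their cohomology. For large $\psi$ this shift is smaller than $(\mu-1)\psi$, so Lemma \ref{crit} applies.

The same argument compares $\cC_{\Gamma,1}$ with the analogue of $\cR_1$ built from $\mfa_{\Gamma,\psi}$. That analogue is compared with $\cR_1$ by \eqref{cones} and Lemma \ref{shift}.
\end{proof}

\section{The signature as a trace}\label{proof}

\subsection{Marked complexes}

We use graded free resolutions, as in Fulton's proof of the fixed point formula \cite{Ful}. Let $\PP$ be a product of projective spaces, of total dimension $r$, and let $R$ be its multigraded coordinate ring. Modules are finitely generated, in degrees which are positive in each factor. A \emph{Frobenius map} multiplies degrees by $q$ and satisfies $u(gm)=g^qu(m)$. For a free module $L$, let $G(L)=H^r(\PP,\widetilde L)$, placed in degree $r$. This is the only cohomology of $\widetilde L$. We write $L(y)$ for the fibre of $\widetilde L$ at $y$.

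\begin{Lem}[see \cite{Ful}]\label{fulton}
\begin{enumerate}
\item For a Frobenius endomorphism $u$ of a free module $L$, we have $\tr(u\,|\,G(L))=\sum_{y\in\PP(k)}\tr(u\,|\,L(y))$.
\item Let $y\in\PP(k)$. If a Frobenius-linear endomorphism $u$ of a finitely generated $\cO_{\PP,y}$-module $M$ is lifted to a finite free resolution $L$, then $\tr(u\,|\,L(y))=\tr(u\,|\,M(y))$.
\end{enumerate}
\end{Lem}

\begin{proof}
For (1) we reduce to rank one and to $u(g)=x^mg^q$. Both sides are $1$ if all the $m_j$ are positive multiples of $q-1$, and $0$ otherwise. For (2), the trace on the fibre is additive in short exact sequences. Indeed, for a stable submodule $M'\subset M$, the Artin--Rees lemma shows that $u$ is nilpotent on $(M'\cap\mfm M)/\mfm M'$.
\end{proof}

Fix a large divisor $A_{\max}$ at infinity on $\Gamma$. Consider the finite poset of divisors $A\leq A_{\max}$ which are supported at infinity and have all their coefficients there positive. A \emph{system} is a triple of graded $R\otimes\Lambda$-modules $M_j(A)$, with linear transitions for $A\geq A'$ and with natural negligible maps
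\[M_3(A)\xrightarrow{\ b\ }M_2(A)\xrightarrow{\ a\ }M_1(A)\xrightarrow{\ F\ }M_3(\min(qA,A_{\max})).\]
Here $a,b$ are linear of degree zero and $F$ is a Frobenius map. A system is \emph{free} if each functor $M_j$ is a finite sum of shifts of $R$ or $R\otimes\Lambda$, each placed on a set $\{A\leq A_0\}$. In that case $a$ and $b$ have natural $R$-linear primitives, defined on generators as in Lemma \ref{negl}. A \emph{resolution} is a finite resolution by free systems which remains exact on $\sigma$-invariants.

\begin{Lem}\label{resol}
Let $\bL_0$ be a bounded complex of free systems, in degrees $\leq0$, with a morphism to a system $\bM$. Then $\bL_0$ is a split subcomplex of a resolution $\bL$ of $\bM$.

After any localization of $R$, a natural linear primitive of $b$ on $\bM$ lifts to a natural linear primitive on $\bL$ which commutes with $d$. A given such lift on $\bL_0$ can be extended. The same holds for $a$.
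\end{Lem}

\begin{proof}
Choose free functors which surject onto the $M_j$ and onto their invariants. Lift $a,b,F$ on generators, sending each invariant generator into the image of $\nu$. Add the degree zero term of $\bL_0$ as a direct summand. The kernel is again a system, because its $\hH$ injects into that of the free system. Now iterate. The process stops because graded modules over the tensor product of $R$, $\cA$ and the incidence algebra of the poset have finite projective dimension, and the projective ones are the free functors.

A primitive $t$ is lifted by induction on the degree. Take any primitive $t_0$ on the new summand. Then $dt_0+td$ is equivariant, with values in the next syzygy. So it equals $dg$ for an equivariant $g$, and we take $t=t_0+g$.
\end{proof}

A bounded complex $\bL$ of free systems gives a finite-dimensional cycle $G(\bL)$, through $\psi\mapsto\min(A(\psi),A_{\max})$. Choose natural linear primitives $s,t$ of $a,b$. The gauges $(0,t)$ all define the same element $[t]\in\cT(G\bL)$.

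\begin{Def}
A \emph{marking} of $\bL$ is the choice, for each $y\in\PP(k)$, of a natural primitive $t_y$ of $b$ on $\bL(y)$ which commutes with $d$. For a marked complex we put
\[\ell_y=\tr\big(s(t+t_y)F\,\big|\,L_1(A)(y)\big),\qquad o(\bL)=[t]+\sum_{y\in\PP(k)}\ell_y\ \in\ \cT(G\bL).\]
\end{Def}

By cyclicity of the trace, $\ell_y$ is unchanged when $A$ is replaced by $\min(qA,A_{\max})$. So it does not depend on $A$.

\begin{Lem}\label{marked}
The element $o(\bL)$ does not depend on $s$ and $t$. Let $\bL\subset\bL'$ be a split inclusion compatible with the markings. If the quotient is null at $\psi$ by means of $R$-linear homotopies, then the induced isomorphism takes $o(\bL)$ to $o(\bL')$.
\end{Lem}

\begin{proof}
Independence of $s$ follows from Lemma \ref{negl}. Replacing $t$ by $t'$ changes $[t]$ by the trace of $s(t+t')F$ on $G(L_1)$. It changes $\sum\ell_y$ by the same amount, by Lemma \ref{fulton}(1).

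The element $o$ is additive. So it remains to see that, for the quotient, it is the origin. Let $H$ be an $R$-linear homotopy with $\partial H=\iota$. Taking $H^*=0$, we find that the origin is $[t]+\tr(\omega FH)$. This trace is the sum of the traces on the fibres. On a fibre, $\partial t_y=0$, and the second rule of \eqref{rules} gives $\tr(\omega FH)=\ell_y$.
\end{proof}

\subsection{Orders}

Embed $Y_{\Gamma_1}$ in a projective space $\PP_1$, and transport this by $f$ to an embedding $Y_{\Gamma_2}\subset\PP_2$. Choose an embedding $Y_\Gamma\subset\PP_3$, and view $Y_\Gamma$ inside $\PP_1\times\PP_2\times\PP_3$. Choose $c$ so large that Lemma \ref{large} holds near the segment $\Sigma=\{c_1+c_2=c\}$. Then choose $A_{\max}\geq A(4\psi)$ for all $\psi\in\Sigma$.

The sheaves $\cB_{\Gamma,j}$ make sense with $\cO(-A)$ in place of $\mfa_{\Gamma,\psi}$. For $\Gamma_i$ we use the least multiple of $D_i$ above $A$. Take the sections of their twists in all multidegrees $\geq N$. For large $N$, Serre vanishing shows that we get systems.

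Choose a resolution for $\Gamma_1$ indexed by a long finite chain of multiples of $D_1$, and transport it to $\Gamma_2$. After reindexing by $A$ we get resolutions $\bL^1$ and $\bL^2$. A resolution $\bL$ for $\Gamma$ will be chosen below.

Let $\check C$ denote the alternating \v Cech complex of the standard cover, taken factor by factor. Near $\Sigma$ we have equivalences
\begin{equation}\label{zigzag}
G\bL\leftarrow\check C\bL\to\check C\God\cB_\Gamma\leftarrow\God\cB_\Gamma\leftarrow\God\cC_\Gamma\to\God\cR.
\end{equation}
The first three are homotopy equivalences in each component. By Proposition \ref{funct} we get an identification $\cT(G\bL)=\cT$, which is the same at all points of $\Sigma$. In the same way $\cT(G\bL^i)=\cT$, using the weight $c\psi_i$.

We mark any of these resolutions as follows. At each $y\in Y_Z(k)$, choose a local rational function $w$ with $w+\sigma w=1$ and $wJ_Z\subset\cO$, for instance \eqref{w}. Lift $w\sigma$ by Lemma \ref{resol}. At points outside $Y_Z$, lift the zero map. Given a total order $<$ on $X(k)$, the marking is \emph{adapted to $<$} if $w(x,x')=0$ at each pair of rational points with $x<x'$. This can be arranged by adding a constant to $w$.

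\begin{Lem}\label{order}
All markings of a given resolution adapted to $<$ give the same element $o$. The elements given by two orders differ by the signature of the permutation which takes one order to the other.
\end{Lem}

\begin{proof}
Consider two choices at $y$, lifting $w\sigma$ and $w'\sigma$. To compute $\ell_y$ we may take for $s$ a lift of $w\sigma$ which commutes with $d$. By Lemma \ref{fulton}(2), the two values of $\ell_y$ differ by the trace of
\[g\longmapsto w(w+w')g^q\]
on the fibre of $\cB_{Z,1}$ at $y$.

Suppose that $y$ lies over the diagonal or at infinity. Then an invariant local generator of $J_Z\cO$ vanishes at $y$. It divides the operator, since $q-2\geq2$, so the trace is zero.

Otherwise $w+w'$ is a regular function on $Y_Z$ near $y$. If $y$ is a pair of conjugate points of degree $2$, the operator exchanges the two factors of $\FF_{q^2}\otimes\bar k$, so its trace is zero. If $y$ is a pair of distinct rational points $x,x'$, the trace is
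\[(w+w')(y)\big(w(x,x')+w(x',x)\big)=(w+w')(y).\]
This is $1$ if the two orders disagree on the pair, and $0$ otherwise.
\end{proof}

We denote these elements of $\cT$ by $o(\bL,<)$ and $o(\bL^i,<)$.

\begin{Prop}\label{compare}
If $c$ is large enough, the resolution $\bL$ can be chosen so that $o(\bL^1,<)=o(\bL,<)=o(\bL^2,<)$.
\end{Prop}

\begin{proof}
For $i=1,2$, write the ambient space as $\PP_i\times\PP'$. For each of the two factors of $\PP'$, with coordinates $u_j$, take the Koszul resolution of the ideal generated by the $u_j^N$. Its terms are sums of principal monomial ideals, so the $q$-th power acts on it. Let $K^i$ be the tensor product of these two complexes. As a complex of sheaves it resolves $\cO_{\PP'}$. Pull-back and multiplication map $\bL^i\otimes K^i$ to the system of $\Gamma$. By Lemma \ref{resol} we choose $\bL$ containing $(\bL^1\otimes K^1)\oplus(\bL^2\otimes K^2)$ as a split subcomplex.

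Fix $i$, and let $G'$ be the top cohomology along $\PP'$. The complexes $\check CK^i$ and $G'K^i$ are graded by Laurent monomials. The part belonging to the monomial $1$ carries all the cohomology. Frobenius is the identity on this part and preserves its complement. In $G'K^i$ this part is a single copy of $k$. We therefore get split inclusions of complexes of free systems on $\PP_i$:
\[\bL^i\subset\bL^i\otimes G'K^i\subset G'\bL.\]
In the same part of $\check CK^i$, choose a cocycle representing $1$. Tensoring with it defines a morphism $\check C\bL^i\to\check C\bL$. With the inclusion above and the pull-back maps, this gives a commutative ladder from the analogue of \eqref{zigzag} for $\Gamma_i$ to \eqref{zigzag} itself. So it is enough to show that $G\bL^i\subset G\bL$ preserves $o$, at the weight $c\psi_i$.

Let $y\in\PP_i(k)$. If $y\in Y_{\Gamma_i}$, take $w$ as in \eqref{w}, adapted to $<$. Since $J_\Gamma\subset I_{\Gamma_i}\cO$, its pull-back is an admissible choice along the whole fibre of $Y_\Gamma$ over $y$. Localize at $y$ in the factor $\PP_i$ only. Lift $w\sigma$, or zero if $y\notin Y_{\Gamma_i}$, to $\bL^i$. Tensor with $K^i$, and extend to $\bL$ by Lemma \ref{resol}. This gives adapted markings of $\bL^i$ and $\bL$, and a marking of $G'\bL$ which extends that of $\bL^i$. Lemma \ref{fulton}(1), applied on each $\{y\}\times\PP'$, gives $o(G'\bL)=o(\bL)$.

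It remains to check the hypothesis of Lemma \ref{marked} for $G'\bL/\bL^i$. In internal degree $e\geq N$, its first component computes the cone of
\[R\Gamma\big(Y_{\Gamma_i},\cB_{\Gamma_i,1}\otimes\cO_{\PP_i}(e)\big)\to R\Gamma\big(Y_\Gamma,\cB_{\Gamma,1}\otimes\cO_{\PP_i}(e)\big).\]
The same holds for the invariants. The map $Y_\Gamma\to Y_{\Gamma_i}$ is an isomorphism away from infinity. As in Lemma \ref{large}, a fixed shift along $\Omega_i$ kills the cohomology of these cones. The shift is independent of $e$, $c$, $N$ and the resolutions, and so is the range of degrees of the cohomology. The truncation argument of Lemma \ref{crit}, over $R\otimes\cA$, shows that a fixed multiple of this shift is $R$-linearly homotopic to zero. Hence the quotient is null at $c\psi_i$, provided that $c$ was chosen large enough.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

For a total order $<$ on $X(k)$, put
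\[\chi_i(<)=o(\bL^i,<)-\mathbf 0\ \in k.\]
This element can be computed using only the compactification $\Gamma_i$, the resolution $\bL^i$ and the restriction of $\cR$ to the ray $\Omega_i$. The automorphism $f$ acts on $\mfX$ and carries the data for $i=2$ to the data for $i=1$. Hence $\chi_2(<)=\chi_1(<')$, where $<'$ is the image of $<$ under $f$. By Lemma \ref{order},
\[\chi_2(<)=\chi_1(<)+\eps(f).\]
Proposition \ref{compare} gives $\chi_1(<)=\chi_2(<)$. Therefore $\eps(f)=0$. \qed

\begin{thebibliography}{99}

\bibitem{ALNZ} S.~Asgarli, K.-W.~Lai, M.~Nakahara and S.~Zimmermann. Bijective Cremona transformations of the plane. \emph{Selecta Math.}, 28, 2022. ArXiv:1910.05302.

\bibitem{BR} M.~Baker and R.~Rumely. \emph{Potential theory and dynamics on the Berkovich projective line}. Amer. Math. Soc., 2010.

\bibitem{Bar} W.~Bartenwerfer. Die h\"oheren metrischen Kohomologiegruppen affinoider R\"aume. \emph{Math. Ann.}, 241:11--34, 1979.

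\bibitem{Ber} V.~Berkovich. \emph{Spectral theory and analytic geometry over non-Archimedean fields}. Amer. Math. Soc., 1990.

\bibitem{Berl} E.~Berlekamp. An analog to the discriminant over fields of characteristic two. \emph{J. Algebra}, 38:315--317, 1976.

\bibitem{Bre} G.~Bredon. \emph{Sheaf theory}. Second edition, Springer, 1997.

\bibitem{Can} S.~Cantat. Birational permutations. \emph{C. R. Math. Acad. Sci. Paris}, 347:1289--1294, 2009.

\bibitem{FK} K.~Fujiwara and F.~Kato. \emph{Foundations of rigid geometry I}. Eur. Math. Soc., 2018.

\bibitem{Ful} W.~Fulton. A fixed point formula for varieties over finite fields. \emph{Math. Scand.}, 42:189--196, 1978.

\bibitem{GLU} A.~Genevois, A.~Lonjou and C.~Urech. Cremona groups over finite fields, Neretin groups, and non-positively curved cube complexes. ArXiv:2110.14605, 2021.

\bibitem{KST} M.~Kerz, F.~Strunk and G.~Tamme. Towards Vorst's conjecture in positive characteristic. \emph{Compos. Math.}, 157:1143--1171, 2021.

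\bibitem{Lac} O.~Lacourte. Signature for piecewise continuous groups. ArXiv:2002.12851, 2020.

\bibitem{Mau1} S.~Maubach. Polynomial automorphisms over finite fields. \emph{Serdica Math. J.}, 27:343--350, 2001.

\bibitem{Mau2} S.~Maubach. A problem on polynomial maps over finite fields. ArXiv:0802.0630, 2008.

\bibitem{Sch} P.~Scholze. $p$-adic Hodge theory for rigid-analytic varieties. \emph{Forum Math. Pi}, 1:e1, 2013.

\bibitem{Tem} M.~Temkin. Relative Riemann--Zariski spaces. \emph{Israel J. Math.}, 185:1--42, 2011.

\bibitem{vdK} W.~van der Kulk. On polynomial rings in two variables. \emph{Nieuw Arch. Wisk.}, 1:33--41, 1953.

\bibitem{vdP} M.~van der Put. Cohomology on affinoid spaces. \emph{Compos. Math.}, 45:165--198, 1982.

\end{thebibliography}
\end{document}
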